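\documentclass[11pt,leqno]{amsproc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\cn}{div}
\DeclareMathOperator{\RE}{Re}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\xR{\mathbf{R}}
\def\xZ{\mathbf{Z}}
\def\xC{\mathbf{C}}
\def\xM{\mathbf{M}}
\def\cW{\mathcal{W}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\ov{\overline}
\numberwithin{equation}{section}

\title{Generic growth of Sobolev norms for gravity water waves in a canal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three-dimensional irrotational gravity waves, without surface tension, in a deep
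canal of infinite length. We prove that the smooth finite-energy data whose solution is
global and bounded in a fixed Sobolev space $H^{s_0}$ form a meagre set. A generic wave,
however small, therefore breaks down in finite time or has an unbounded $H^{s_0}$ norm.
The proof rests on a cascade of four-wave collisions, driven by the standing waves that
oscillate across the canal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of gravity water waves in a straight canal with
vertical walls.

Alazard, Burq and Zuily~\cite{ABZ} solved the Cauchy problem for gravity waves, locally in
time, for Lipschitz velocities. They were motivated by the possible formation of
singularities and by Boussinesq's problem of waves in a canal, to which they returned
in~\cite{ABZ2}. The next question is whether the regularity of a wave persists for all
time. On the open sea the answer is positive for small waves. For localized data this is due
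to Germain--Masmoudi--Shatah~\cite{GMS} and Wu~\cite{Wu11} in three dimensions, and to
Ionescu--Pusateri~\cite{IP} and Alazard--Delort~\cite{AD} in two. Recently
Ifrim--Pineau--Tataru~\cite{IPT} removed the localization in three dimensions: on $\xR^2$, a
whole ball of a Sobolev space consists of data whose solutions are global and uniformly
bounded.

When dispersion is weaker, wave turbulence predicts that resonant interactions carry energy
to ever higher frequencies, and that they do so for typical solutions. For the cubic
Schr\"odinger equation, particular solutions with large growth were built by
Colliander--Keel--Staffilani--Takaoka--Tao~\cite{CKSTT} on the torus, and unbounded ones by
Hani--Pausader--Tzvetkov--Visciglia~\cite{HPTV} on cylinders. For water waves, the growth
results of Hu--Luo--Yao~\cite{HLY} and Langella--Maspero--Murgante--Terracina~\cite{LMMT}
also concern particular solutions, and they use vorticity. Generic statements are much rarer.
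G\'erard--Grellier~\cite{GG} proved one for the integrable Szeg\H{o} equation, and
Alazard--Said~\cite{AS} for the two-dimensional Euler equation. We know of none for water
waves.

We show here that the conclusion of~\cite{IPT} is reversed in a canal. No ball, around any
initial state, consists of data with global bounded solutions. In fact such data are
exceptional in the sense of Baire.

\subsection{The domain}
Let $x=(x_1,x_2)$ be the horizontal variables and $y$ the vertical one. At time $t$ the
fluid fills
$$
\{(x,y)\,:\,x_1\in\xR,\ 0<x_2<\pi,\ y<\eta(t,x)\}.
$$
By scaling, it is no restriction to fix the width of the canal and to set $g=1$. As
in~\cite{ABZ2}, we reflect across the walls and work with functions on the cylinder
$$
\xM=\xR\times(\xR/2\pi\xZ)
$$
that are even in $x_2$. Wave vectors are written $k=(\xi,n)\in\xR\times\xZ$, and we set
$$
\omega(k)=|k|^{1/2},\qquad v(k)=\partial_\xi\omega(k),\qquad \Lambda=\omega(D).
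$$

\subsection{The equations}
Let $\psi$ be the trace of the velocity potential on the free surface, and let $G(\eta)$ be
the Dirichlet--Neumann operator (see Section~\ref{S:DN}). The equations of
Zakharov~\cite{Za} and Craig--Sulem~\cite{CS} are
\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\partial_t\eta=G(\eta)\psi,\\
&\partial_t\psi=-\eta-\frac12|\nabla\psi|^2
+\frac12\frac{(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)^2}{1+|\nabla\eta|^2}.
\end{aligned}
\right.
\end{equation}
Since $\psi$ is defined up to a constant, we regard \eqref{WW} as an equation for
$$
u=\eta+i\Lambda\psi .
$$
We write $H^s=H^s(\xM;\xC)$ and $H^\infty=\bigcap_sH^s$, and we denote by $H^s_{\rm ev}$ the
subspace of functions even in $x_2$. When the slope is bounded, $\|u\|_{L^2}^2$ is comparable
to the conserved energy. Growth of $\|u\|_{H^s}$ thus reflects a transfer to high
frequencies.

Throughout, $s_0$ is a large absolute constant, fixed in Section~\ref{S:end}. A
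\emph{solution} on an interval $I$ is a function $u\in L^\infty_{\rm loc}(I;H^{s_0})$
satisfying \eqref{WW} in the sense of distributions. By Lemma~\ref{L:DN} below it is locally
Lipschitz with values in $L^2$, so its value at each time is well defined.

\subsection{Main results}

\begin{theo}\label{T1}
There exists $s_0$ with the following property. Let $s_0+1\le s\le\infty$. The set of
$u_0\in H^s_{\rm ev}$ for which \eqref{WW} has a solution on $[0,\infty)$ with
$$
u(0)=u_0,\qquad \sup_{t\ge0}\|u(t)\|_{H^{s_0}}<\infty
$$
is a countable union of closed sets with empty interior. Hence, for $u_0$ in a dense
$G_\delta$ subset of $H^s_{\rm ev}$, either there is no global solution, or
$$
\limsup_{t\to+\infty}\|u(t)\|_{H^{s_0}}=+\infty .
$$
The same holds with $H^s$ in place of $H^s_{\rm ev}$.
\end{theo}

This follows from an instability result in finite time, in which one perturbation works
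for all initial states.

\begin{theo}\label{T2}
Let $s\ge0$, $\delta>0$ and $R>0$. There exist $t_*>0$ and $u_*\in H^\infty_{\rm ev}$, with
$\|u_*\|_{H^s}\le\delta$, such that the following holds. For every $u_0\in H^{s_0}$ and every
sufficiently large $\lambda$, no solution on $[0,t_*]$ with initial datum
$$
u_0(x)+u_*(x_1-\lambda,x_2)
$$
satisfies $\sup_{[0,t_*]}\|u(t)\|_{H^{s_0}}\le R$.
\end{theo}

\begin{rema}
The index $s_0$ does not depend on $s$. The perturbation is small in as strong a norm as one
wishes, while a fixed norm becomes large. The case $u_0=0$ says that still water is unstable
in this sense.
\end{rema}

\begin{rema}
The theorems have three limitations. They do not decide between breakdown in finite time and
growth in infinite time. The index $s_0$ is large, far above the threshold of~\cite{ABZ}, and
we have not computed it. Finally, the depth is infinite.

The proofs use neither the local existence theory~\cite{Wu99,La,ABZ,ABZ2} nor uniqueness. We
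only derive a contradiction from an assumed bound.
\end{rema}

\subsection{The mechanism}
The canal carries standing \emph{cross-waves} $\cos x_2$, whose group velocity is zero. Send
over a cross-wave a longitudinal \emph{pulse} of nearly the same frequency. The two waves
produce a nearly steady Stokes drift, of the size of the product of their amplitudes. This
drift scatters a short wave of wave number $j$, the \emph{signal}, into one of wave number
close to $j+1$. The rate is $j$ times the drift.

Short gravity waves are slow. The signal therefore stays for a long time on a cross-wave of
unit length, and a long weak pulse converts it almost completely. We shall see that the step
$j\to j+1$ requires a cross-wave and a pulse of energy $O(j^{-6/5})$. This is summable, so a
small amount of energy at wave number one lifts the signal to arbitrarily high frequency.
To perturb a given wave, we place this cascade far down the canal.

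Several ingredients are borrowed. The normal form goes back to Zakharov~\cite{Za}, and the
amplitude equations are those of resonant geometric optics~\cite{JMR}. The effect of long
waves on short ones was computed by Longuet-Higgins--Phillips~\cite{LHP}, and the
cancellations in the four-wave coefficient in this regime are studied in~\cite{KNPS}. We
prove the case that we need. Climbing a ladder of frequencies by successive resonances is a
known device for Schr\"odinger equations~\cite{CKSTT,Ch}. The passage from instability to
generic growth by Baire's theorem is due to Hani~\cite{Ha}, and the use of remote
perturbations is in the spirit of Bourgain--Li~\cite{BL}.

\subsection{Plan of the paper}
Section~\ref{S:DN} collects two facts on the Dirichlet--Neumann operator. In
Section~\ref{S:NF} we show that a solution bounded in $H^{s_0}$ follows the resonant amplitude
equations. In Section~\ref{S:coef} we compute one interaction coefficient. The cascade is
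built in Section~\ref{S:cascade}, and the theorems are proved in Section~\ref{S:end}.

\section{The Dirichlet--Neumann operator}\label{S:DN}

\subsection{Definition and expansion}
Flatten the fluid domain to $\xM\times\xR_-$ by $y\mapsto y-\eta(x)$. The Dirichlet integral
becomes $\langle(I+\mathsf P)\nabla_{x,y}\phi,\nabla_{x,y}\phi\rangle$, where
$$
\mathsf P=\begin{pmatrix}0&-\nabla\eta\\-\nabla\eta^{\top}&|\nabla\eta|^2\end{pmatrix}.
$$
Let $\Pi$ be the orthogonal projection of $L^2(\xM\times\xR_-)^3$ onto the closure of
$\nabla_{x,y}C_0^\infty$. Let $\mathsf Eh=\nabla_{x,y}e^{y|D|}\Lambda^{-1}h$. Then $\mathsf E$
is an isometry defined on $L^2(\xM)$, and $\Pi\mathsf E=0$. Both $\Pi$ and $\mathsf E$ are
Fourier multipliers in $x$, with operator-valued symbols of norm at most one. By the
Lax--Milgram lemma, the gradient $U$ of the flattened potential is the unique $L^2$ solution
of
\begin{equation}\label{varia}
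(I-\Pi)U=\mathsf E\Lambda\psi,\qquad \Pi(I+\mathsf P)U=0 .
\end{equation}
The usual variational definition of the Dirichlet--Neumann operator reads
$\Lambda^{-1}G(\eta)\psi=\mathsf E^*(I+\mathsf P)U$.

\begin{lemm}\label{L:DN}
Let $m\ge0$ be an integer.
\begin{enumerate}[(i)]
\item The norm of $\Lambda^{-1}G(\eta)\Lambda^{-1}$ on $H^m$ is bounded by a function of
$\|\nabla\eta\|_{W^{m,\infty}}$.
\item If $\|\nabla\eta\|_{W^{m,\infty}}$ is small, this operator is the sum of a convergent
power series in $\nabla\eta\in W^{m,\infty}$. The term of degree $p$ is a multilinear Fourier
multiplier with symbol bounded by $C^p|k_1|\cdots|k_p|$, where $k_1,\dots,k_p$ are the
frequencies of the factors $\eta$.
\end{enumerate}
\end{lemm}
\begin{proof}
The matrix $I+\mathsf P$ is uniformly positive. Differentiating \eqref{varia} in $x$ and
arguing by induction on $m$, we bound $U$ in $L^2_yH^m_x$. This gives (i). For (ii), expand
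$\mathsf E^*(I+\mathsf P)(I+\Pi\mathsf P)^{-1}\mathsf E$ in a Neumann series.
\end{proof}

The first terms of $G=G_0+G_1+G_2+\cdots$ are classical~\cite{CS}: $G_0=|D|$ and
\begin{equation}\label{G12}
\begin{aligned}
G_1(\eta)\psi&=-\cn(\eta\nabla\psi)-|D|(\eta|D|\psi),\\
G_2(\eta)&=-\tfrac12\bigl(|D|^2\eta^2|D|+|D|\eta^2|D|^2-2|D|\eta|D|\eta|D|\bigr).
\end{aligned}
\end{equation}

\subsection{Weak limits of solutions}

\begin{lemm}\label{L:weak}
Let $I=[0,t_*]$ or $I=[0,\infty)$. Let $u_n$ be solutions on $I$ with
$\|u_n(t)\|_{H^{s_0}}\le R$, and assume that $u_n(0)\rightharpoonup u_0$ in $L^2$. Then there
is a solution on $I$ with datum $u_0$ and with the same bound.
\end{lemm}
\begin{proof}
By Lemma~\ref{L:DN}, $\partial_tu_n$ is bounded in $L^\infty(I;L^2)$. After extraction,
$u_n(t)\rightharpoonup u(t)$ in $H^{s_0}$ for every $t$. Fix $t$. Then
$\mathsf P_n\to\mathsf P$ boundedly and locally uniformly. If $U$ is a weak limit point of
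the bounded sequence $U_n$, it follows that $\mathsf P_nU_n\rightharpoonup\mathsf PU$ along
the subsequence, so $U$ solves \eqref{varia}. By uniqueness for \eqref{varia}, we get
$G(\eta_n)\psi_n\rightharpoonup G(\eta)\psi$. The functions $G(\eta_n)\psi_n$, $\nabla\psi_n$
and $\nabla\eta_n$ are bounded in $H^2$, so they converge locally uniformly. Hence both
right-hand sides of \eqref{WW} converge weakly in $H^2$. We conclude by dominated convergence
in $t$.
\end{proof}

\section{Reduction to the resonant system}\label{S:NF}

\subsection{Multilinear operators}
We write $f(x)=\int e^{ik\cdot x}\hat f(k)\,dk$, where $dk$ is the product of Lebesgue and
counting measures. Set $\|f\|_{\cW^m}=\int\langle k\rangle^m|\hat f(k)|\,dk$, so that
$H^{m+2}\subset\cW^m\subset W^{m,\infty}$. For a complex number put $z^+=z$ and $z^-=\bar z$.
An operator is \emph{admissible of degree $p$} if it is a finite sum of maps
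$$
M(f_1,\dots,f_p)=\int e^{i(\sigma_1k_1+\dots+\sigma_pk_p)\cdot x}\,
\mathfrak m(k_1,\dots,k_p)\prod_{l}\hat f_l(k_l)^{\sigma_l}\,dk_l ,
$$
with signs $\sigma_l$ and with $|\mathfrak m|\le C\prod_l\langle k_l\rangle^{c}$. We write
$M(f)=M(f,\dots,f)$. This class is stable under composition. By Young's inequality, for any
choice of $i$,
\begin{equation}\label{young}
\|M(f_1,\dots,f_p)\|_{H^m}\les\|f_i\|_{H^{m+c}}\prod_{l\ne i}\|f_l\|_{\cW^{m+c}} .
\end{equation}
In this section $c$ denotes various absolute numbers of derivatives.

Introduce the canonical variable $z=2^{-1/2}\Lambda^{-1/2}u$ and the operator $L=-i\Lambda$.
By Lemma~\ref{L:DN}, system \eqref{WW} becomes
\begin{equation}\label{taylor}
\partial_tz=Lz+F_2(z)+\dots+F_5(z)+F_{>5}(z),
\end{equation}
where $F_p$ is admissible of degree $p$. The system is at most quadratic in $\psi$, so each
term of $F_{>5}$ contains at least four factors $\nabla\eta$. Therefore
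\begin{equation}\label{reste}
\|F_{>5}(z)\|_{H^m}\les\|z\|_{\cW^{m+c}}^4
\end{equation}
when $z$ is bounded in $H^{m+c}$ and small in $\cW^{m+c}$. The system is
Hamiltonian~\cite{Za}: $F_p=-i\partial_{\bar z}\mathcal H_{p+1}$, with
$\mathcal H_{p+1}=\frac12\int\psi\,G_{p-1}(\eta)\psi\,dx$.

\subsection{Normal form}

\begin{lemm}\label{L:NF}
There are admissible operators $Q_2$, $Q_3$, $\cN$, of degrees $2$, $3$, $3$, such that
$\Phi(z)=z+Q_2(z)+Q_3(z)$ satisfies
\begin{equation}\label{conj}
D\Phi(z)\bigl(Lz+F_2(z)+\dots+F_5(z)\bigr)=L\Phi(z)+\cN(\Phi(z))+M_{\ge4}(z),
\end{equation}
where $M_{\ge4}$ is a finite sum of admissible operators of degree at least four. Moreover
$\cN=-i\partial_{\bar z}\mathcal K$ for a real quartic form $\mathcal K$, invariant under
$x_2\mapsto-x_2$. At each point $k^0=(k_1^0,k_2^0,k_3^0)$ where the three input frequencies
and the output frequency are nonzero, the symbols of $\cN$ satisfy
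$\mathfrak m(k)=\mathfrak m(k^0)+O(|k-k^0|)$.
\end{lemm}
\begin{proof}
Let $k_1+k_2+k_3=0$, and let $k_-$ and $k_+$ be the least and the greatest of the $|k_l|$. By
\eqref{G12}, the symbol of $\mathcal H_3$ is a combination of permutations of
$$
|k_1|^{1/4}|k_2|^{-1/4}|k_3|^{-1/4}\bigl(k_2\cdot k_3+|k_2||k_3|\bigr).
$$
The last factor lies between $0$ and $\min(\frac12|k_1|^2,2|k_2||k_3|)$, so this symbol is
$O(k_-^{3/4}k_+)$. On the other hand, the inequality
$\sqrt a+\sqrt b-\sqrt{a+b}\ge\frac12\min(\sqrt a,\sqrt b)$ gives
\begin{equation}\label{3waves}
|\omega(k_1)\pm\omega(k_2)\pm\omega(k_3)|\ge\tfrac12k_-^{1/2}.
\end{equation}
Put $[X,X']=DX'\,X-DX\,X'$. Dividing the symbol of $\mathcal H_3$ by these phases, we obtain
an admissible Hamiltonian field $Q_2$ with $[Q_2,L]=F_2$. Take $Q_3=\frac12DQ_2\,Q_2$, so that
$\Phi$ is the cubic Taylor polynomial of the time one flow of $Q_2$. The Lie series gives
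\eqref{conj} with $\cN=F_3-\frac12[Q_2,F_2]$, and this field is Hamiltonian.

By \eqref{G12}, the symbols of $F_3$ are Lipschitz near $k^0$. Each term of $[Q_2,F_2]$ is a
product of two symbols of $\mathcal H_3$ sharing one frequency $q$, divided by one phase. It
is smooth near $k^0$ unless $q$ vanishes at $k^0$. In that case it is
$O(|q|^{3/4+3/4-1/2})=O(|q|)$, and we give it the value $0$ at $q=0$.
\end{proof}

We write the part of $\cN(w)$ that contains exactly one conjugate as
$$
-i\int e^{ik\cdot x}\,T(k,k_1,k_2,k_3)\,\ov{\hat w(k_1)}\hat w(k_2)\hat w(k_3)\,
dk_1dk_2dk_3,\qquad k=k_2+k_3-k_1 .
$$
The coefficient $T$ is symmetric in $(k,k_1)$ and in $(k_2,k_3)$. It is conjugated when the
two pairs are exchanged, it is invariant under $n\mapsto-n$, and it grows at most
polynomially. We call $(k,k_1,k_2,k_3)$ a \emph{resonant quartet} if
$$
k+k_1=k_2+k_3,\qquad\omega(k)+\omega(k_1)=\omega(k_2)+\omega(k_3).
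$$
If $k_1,k_2,k_3$ are nonzero, then so is $k$, by \eqref{3waves}. The other parts of $\cN$ have
no resonances with nonzero inputs, since $\omega$ is strictly subadditive.

\subsection{A bilinear estimate}

\begin{lemm}\label{L:bil}
If $M$ is admissible of degree two and $t_1\ge1$, then
$$
\|M(e^{tL}f,e^{tL}g)\|_{L^2([0,t_1]\times\xM)}\les t_1^{1/3}\|f\|_{H^c}\|g\|_{H^c}.
$$
The constants depend only on the pointwise bound for the symbol.
\end{lemm}
\begin{proof}
Since $\partial_\xi^2\omega=\frac14(2n^2-\xi^2)|k|^{-7/2}$, homogeneity gives
$|\partial^2_\xi\omega|+|\partial_\xi^3\omega|\gtrsim\langle k\rangle^{-5/2}$. By van der
Corput's lemma, for $l,n\in\xZ$,
$$
\Bigl|\int_l^{l+1}e^{i(x_1\xi-t\omega(\xi,n))}d\xi\Bigr|\les\langle(l,n)\rangle^{c}|t|^{-1/3}.
$$
The $TT^*$ argument yields an $L^{12}_tL^4_x$ bound on each of these frequency intervals.
Summing over $(l,n)$, we get
$\|e^{tL}f\|_{L^4(I\times\xM)}\les|I|^{1/6}\|f\|_{H^c}$ for every interval $I$.

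Multiply $M(e^{tL}f,e^{tL}g)$ by $e^{-t^2/t_1^2}$, which has a positive Fourier transform. The
modulus of the space-time Fourier transform can only increase if we replace $\hat f$ and
$\hat g$ by their moduli, and the symbol by $C\langle k_1\rangle^c\langle k_2\rangle^c$. The
operator is then a product of two free waves or of their conjugates. Plancherel's theorem and
the $L^4$ bound finish the proof.
\end{proof}

\subsection{Approximation of bounded solutions}

\begin{defi}
A \emph{configuration} on $[0,\tau_*]$ is a family of functions
$a_k\in C_0^\infty([0,\tau_*]\times\xR)$, indexed by $k\in\xR\times\xZ\setminus\{0\}$, of
which finitely many are nonzero, such that for every $k$
\begin{equation}\label{res}
\bigl(\partial_\tau+v(k)\partial_X\bigr)a_k
=-i\sum T(k,k_1,k_2,k_3)\,\ov{a_{k_1}}a_{k_2}a_{k_3}.
\end{equation}
The sum is over the resonant quartets with first element $k$.
\end{defi}

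To a configuration we associate the function
$$
a^\eps(t,x)=\eps\sum_ka_k(\eps^2t,\eps^2x_1)\,e^{i(k\cdot x-\omega(k)t)} .
$$
For every $m$, it is $O(1)$ in $H^m$ and $O(\eps)$ in $\cW^m$.

\begin{prop}\label{P:approx}
Assume that $s_0$ exceeds an absolute constant. Given a configuration and $R>0$, there are
$\eps_0,C>0$ such that the following holds for $\eps<\eps_0$. If $u$ is a solution on
$[0,\tau_*\eps^{-2}]$ with $z(0)=a^\eps(0)$ and $\|u(t)\|_{H^{s_0}}\le R$, then
$\|z(t)-a^\eps(t)\|_{L^2}\le C\eps$ on this interval.
\end{prop}
\begin{proof}
We write $a=a^\eps$. Constants may depend on the configuration and on $R$. The proof uses
\eqref{young}, \eqref{reste} and Lemma~\ref{L:bil} a fixed number of times. It therefore
involves at most $m_0$ derivatives of $z$, where $m_0$ is absolute, and we require
$s_0\ge100\,m_0$. The symbol $O(\cdot)$ refers to a space $H^m$ whose index starts at $m_0$
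and drops by a fixed amount at each use.

By Lemma~\ref{L:DN}, $\partial_tz\in L^\infty_tL^2_x$. By continuity, it is enough to prove
the estimate on an interval $[0,t_2]$ on which $\|z-a\|_{L^2}\le\eps^{0.99}$. There $z-a$ is
bounded in $H^{s_0}$, and interpolation gives
$$
z-a=O(\rho),\qquad\rho=\eps^{0.98}.
$$
By \eqref{young}, an admissible operator of degree $p\ge2$ maps $z$ to
$O(\eps^{p-1}+\rho^p)$. Hence, by \eqref{taylor}, \eqref{reste} and \eqref{conj}, the function
$w=\Phi(z)$ satisfies
$$
w=z+O(\eps),\qquad(\partial_t-L)w=\cN(w)+O(\eps^3).
$$

\smallskip\noindent{\sc Step} 1. \emph{The approximate solution.}
Expand $\cN(a)$ as a finite sum of terms $F=e^{-i\Omega t}\tilde F$, one for each choice of
three wave vectors and three signs. Here $\Omega=\sum\sigma_l\omega(k_l)$, and we put
$k=\sum\sigma_lk_l$. Each factor is concentrated within $O(\eps^2)$ of its wave vector, with
rapidly decreasing tails, and $|\omega(k+q)-\omega(k)|\le|q|^{1/2}$. Therefore
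$$
\tilde F=O(\eps^2),\qquad\partial_t\tilde F=O(\eps^4),\qquad
(\Lambda-\omega(k))\tilde F=O(\eps^3).
$$
If $\Omega\neq\omega(k)$, the function $F/(i(\omega(k)-\Omega))$ is mapped by $\partial_t-L$
to $F+O(\eps^3)$. Let $a'=O(\eps^2)$ be the sum of these correctors.

If $\Omega=\omega(k)$, the term comes from a resonant quartet. By Lemma~\ref{L:NF}, we may
freeze its symbol at that quartet with an error $O(\eps^4)$. By \eqref{res} and Taylor's
formula for $\omega$, the frozen terms add up to $(\partial_t-L)a+O(\eps^4)$.

It follows that $r=w-a-a'$ satisfies $r=O(\rho)$, $r(0)=O(\eps)$ and
\begin{equation}\label{eqr}
(\partial_t-L)r=D\cN(a)r+3\cN(a,r,r)+\cN(r,r,r)+O(\eps^3),
\end{equation}
where $\cN$ has been symmetrized. In particular $(\partial_t-L)r=O(\rho^3)$.

\smallskip\noindent{\sc Step} 2. \emph{The terms that are nonlinear in $r$.}
Cut $[0,t_2]$ into $O(\eps^{-1})$ intervals $I$ of length at most $\eps^{-1}$. On each of
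them, Duhamel's formula writes $r$ as a superposition of free waves, truncated in time, of
total norm $O(\rho)$. Lemma~\ref{L:bil} thus gives
$\|M(r,r)\|_{L^2(I\times\xM)}\les\eps^{-1/3}\rho^2$. We apply this to $\cN(f,r,r)$, with $f=a$
or $f=r$, for each fixed frequency $k$ of $f$. Since
$$
\int\langle k\rangle^c\|\hat f(\cdot,k)\|_{L^2(I)}\,dk\les\eps^{-1/2}\rho,
$$
Minkowski's inequality and a sum over $I$ give
\begin{equation}\label{nl}
\|\cN(f,r,r)\|_{L^1([0,t_2];L^2)}\les\eps^{-1-1/2-1/3}\rho^3\le\eps .
\end{equation}

\smallskip\noindent{\sc Step} 3. \emph{The linear term.}
Since $\mathcal K$ is real, the $\xC$-linear part of $r\mapsto D\cN(a)r$ is skew-symmetric.
Only the antilinear part contributes to $\RE\langle D\cN(a)r,r\rangle$. This contribution is
the real part of a finite sum of integrals
$$
e^{-i\Omega t}\int_{k_1+k_2=k+k'}\mathfrak m\;b_1(t,k_1)\,b_2(t,k_2)\,
\ov{\hat r(t,k)}\;\ov{\hat r(t,k')} .
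$$
Here $\Omega$ is a constant and $\mathfrak m$ grows polynomially. In every weighted $L^1$
norm, $b_l$ is of size $\eps$ and $\partial_tb_l$ of size $\eps^3$.

In the region $\omega(k)+\omega(k')\le|\Omega|+1$, the frequencies $k$ and $k'$ are bounded.
This part is at most $C\eps^2\|r\|_{L^2}^2$. Elsewhere we have
$|\omega(k)+\omega(k')-\Omega|\ge1$, and we integrate by parts in time. The boundary terms are
at most $C\eps^2\rho^2$. The derivative falls on $b_l$ or produces $(\partial_t-L)r$, so the
remaining integral is at most $C\eps^{-2}(\eps^4\rho^2+\eps^2\rho^4)$. All these terms are
bounded by $C\eps^2$.

\smallskip
Let $e(t)=\sup_{[0,t]}\|r\|_{L^2}$. The energy estimate for \eqref{eqr}, together with
\eqref{nl} and Step~3, gives
$$
e(t)^2\les\eps^2+\eps\,e(t)+\eps^2\int_0^te(t')^2\,dt'.
$$
By Gronwall's lemma $e\les\eps$, and hence $\|z-a\|_{L^2}\les\eps$.
\end{proof}

\section{Interaction of a short wave with two long waves}\label{S:coef}

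\begin{prop}\label{P:coef}
Let $k_A=(0,\pm1)$, let $k_P=(b,0)$ with $1\le b\le2$, and let $K=(\kappa,n)$ with $|n|\le1$.
Assume that $(K',k_A,K,k_P)$ is a resonant quartet. Then, as $\kappa\to+\infty$,
$$
T(K',k_A,K,k_P)=\frac\kappa4+O(\kappa^{1/2}).
$$
\end{prop}
\begin{proof}
The resonance gives $b=1+O(\kappa^{-1/2})$. Put $e_k=e^{i(k\cdot x-\omega(k)t)}$. Solve
$\partial_tw=Lw+\cN(w)$ as a formal series, up to degree three, with first term
$\alpha e_{k_A}+\beta e_{k_P}+\gamma e_K$. The coefficient of $\bar\alpha\beta\gamma$ is
$-2iTt\,e_{K'}$. By \eqref{conj}, $z=\Phi^{-1}(w)$ solves \eqref{WW} to the same order. It has
the same secular term, and its terms of degree two are pure exponentials. We may therefore
read $T$ from \eqref{WW}. Only the monomials dividing $\bar\alpha\beta\gamma$ matter, and
their wave vectors are all nonzero.

\smallskip\noindent{\sc Step} 1. \emph{The long waves.}
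Set $(p_1,\sigma_1)=(k_P,\sqrt b)$ and $(p_2,\sigma_2)=(-k_A,-1)$. Let $B$ and
$V=\nabla\psi-B\nabla\eta$ be the vertical and horizontal velocities at the surface. We
normalize the terms in $\beta$ and $\bar\alpha$ so that their elevations are
$e^{i(p_l\cdot x-\sigma_lt)}$. This amounts to taking $\bar\alpha\beta=2b^{-1/4}$. The other
amplitudes are
$$
\psi_l=-i/\sigma_l,\qquad B_l=-i\sigma_l,\qquad V_l=p_l/\sigma_l .
$$
The mixed term has wave vector $q=p_1+p_2$ and frequency
$\sigma=\sigma_1+\sigma_2=O(\kappa^{-1/2})$. By \eqref{G12}, its amplitudes satisfy
$$
-i\sigma\eta_{12}-|q|\psi_{12}=\sum_{l=1}^2(q\cdot p_l-|q||p_l|)\psi_l,\qquad
-i\sigma\psi_{12}+\eta_{12}=O(1).
$$
The sum vanishes when $b=1$. Hence $\eta_{12}=O(1)$, $\psi_{12}=O(\kappa^{-1/2})$, and
\begin{equation}\label{drift}
V_{12}=iq\psi_{12}-\sigma_1p_2-\sigma_2p_1=k_P+k_A+O(\kappa^{-1/2}).
\end{equation}

\smallskip\noindent{\sc Step} 2. \emph{The short wave.}
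The part $(\dot\eta,\dot\psi)$ that is linear in $\gamma$ solves the equations linearized at
the long waves. In terms of $\theta=\dot\psi-B\dot\eta$, these are (see~\cite{La})
$$
\partial_t\dot\eta+\cn(V\dot\eta)=G(\eta)\theta,\qquad
\partial_t\theta+V\cdot\nabla\theta+(1+\partial_tB+V\cdot\nabla B)\dot\eta=0 .
$$
Replacing $\dot\psi$ by $\theta$ does not change the secular term. The unknowns
$\zeta_\pm=2^{-1/2}(\Lambda^{-1/2}\dot\eta\pm i\Lambda^{1/2}\theta)$ satisfy
$$
i\partial_t\zeta_\pm=\pm\Lambda\zeta_\pm+V\cdot D\zeta_\pm+\mathcal E_\pm(\zeta_+,\zeta_-).
$$
At frequencies $K+O(1)$, the coefficients of $\mathcal E_\pm$ that are linear or quadratic in
the long waves are $O(\kappa^{1/2})$. The linear ones have gradient $O(\kappa^{-1/2})$ in the
frequency. This is clear for the terms that do not involve $G$. For the others, \eqref{G12}
shows that $G_1$ has the symbol $K\cdot(K+p)-|K||K+p|$, which is of order zero in $K$, and that
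the mixed term of $G_2$ has the symbol
$$
-|K||K'|\bigl(|K|+|K'|-|K+p_1|-|K+p_2|\bigr)=O(\kappa).
$$

Let $h_l(K)$ be the coefficient coupling $\zeta_+$ at $K$ to $\zeta_+$ at $K+p_l$. For bounded
$p$ we then have
$$
h_l(K)=O(\kappa),\qquad h_l(K+p)-h_l(K)=V_l\cdot p+O(\kappa^{-1/2}).
$$
The sideband of $\zeta_+$ at $K+p_l$ has amplitude $h_l(K)/d_l$, where
$d_l=\omega(K)+\sigma_l-\omega(K+p_l)$, and $|d_l|\to1$. The sidebands of $\zeta_-$ are
$O(1)$, because their divisors have size $\kappa^{1/2}$. The secular term of $\zeta_+$ is
therefore $-i\mathcal Tt\,e_{K'}$, with
$$
\mathcal T=\frac{h_2(K+p_1)h_1(K)}{d_1}+\frac{h_1(K+p_2)h_2(K)}{d_2}
+V_{12}\cdot K+O(\kappa^{1/2}).
$$
Now $V_2\cdot p_1=V_1\cdot p_2=0$. Moreover, by the resonance,
$$
d_1+d_2=\omega(K)+\omega(K')-\omega(K+p_1)-\omega(K+p_2)=O(\kappa^{-3/2}).
$$
So the two fractions add up to $O(\kappa^{1/2})$, and \eqref{drift} gives
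$\mathcal T=\kappa+O(\kappa^{1/2})$. Since $\mathcal T=2T\bar\alpha\beta=4b^{-1/4}T$, the
result follows.
\end{proof}

\section{The cascade}\label{S:cascade}

This section is devoted to the following result.

\begin{prop}\label{P:cascade}
There are absolute constants $m_1,J_0,C$ such that, for all integers $N>J\ge J_0$, there is a
configuration on some interval $[0,\tau_*]$ with the following properties. It is even in $n$,
we have $a_k(0)=0$ for $|k|>2J$, and, with $\mu=N^{-m_1}$,
$$
\sum_{|k|\le2}\|a_k(0)\|_{L^2}^2\le CJ^{-1/5},\qquad
\sum_{|k|>2}\|a_k(0)\|_{L^2}^2=\mu^2,\qquad
\sum_{|k|\ge N}\|a_k(\tau_*)\|_{L^2}^2\ge\frac{\mu^2}4 .
$$
\end{prop}

All constants in this section are absolute, and $o(1)$ refers to $J\to\infty$.

\subsection{The wave vectors}
Let $n_j\in\{0,1\}$ be the parity of $j$. Put $\kappa_J=J$ and
$\omega_j=\omega(\kappa_j,n_j)$. We define $\kappa_{j+1}=\kappa_j+b_j$ by choosing
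$b_j\in(1,2)$ such that
\begin{equation}\label{ladder}
\sqrt{b_j}-1=\omega(\kappa_j+b_j,n_{j+1})-\omega_j .
\end{equation}
This is possible by the intermediate value theorem, because for bounded $n$
\begin{equation}\label{dl}
\omega(\kappa,n)=\kappa^{1/2}+\tfrac14n^2\kappa^{-3/2}+O(\kappa^{-7/2}).
\end{equation}
We have $0<b_j-1\les j^{-1/2}$ and $j\le\kappa_j\le2j$.

A \emph{type} is a wave vector up to the sign of $n$. We use three kinds of types:
\begin{itemize}
\item the cross-wave $\mathbf A=(0,\pm1)$, with velocity $0$;
\item the pulses $\mathbf P_j=(b_j,0)$, $J\le j<N$, with velocities
$c_j=\frac12b_j^{-1/2}=\frac12+o(1)$;
\item the signals $\mathbf S_j=(\kappa_j,\pm n_j)$, $J\le j\le N$, with velocities $v_j$.
\end{itemize}
Since $v_j=\frac12\kappa_j^{-1/2}+O(j^{-5/2})$, we have
\begin{equation}\label{speeds}
v_j\asymp j^{-1/2},\qquad v_j-v_{j+1}\asymp j^{-3/2}.
\end{equation}

\subsection{The resonances}
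Consider a resonant quartet in which $k_1$ has the type of $k_2$. Then $k$ and $k_3$ have the
same length and the same first component, so they have the same type. We call such a quartet
\emph{passive}, as well as the one obtained by swapping $k_2$ and $k_3$. We call a resonant
quartet an \emph{exchange} if, for some $j$, one of the pairs $\{k,k_1\}$, $\{k_2,k_3\}$ has
types $\{\mathbf S_{j+1},\mathbf A\}$ and the other has types $\{\mathbf S_j,\mathbf P_j\}$.

\begin{lemm}\label{L:res}
Let $J$ be large. Consider a resonant quartet such that the types of $k_1,k_2,k_3$ all belong
to one of the sets
$$
\{\mathbf A,\mathbf P_J,\dots,\mathbf P_{N-1}\},\qquad
\{\mathbf S_j,\mathbf P_J,\dots,\mathbf P_{N-1}\},\qquad
\{\mathbf A,\mathbf P_j,\mathbf S_j,\mathbf S_{j+1}\}.
$$
Then it is passive or it is an exchange.
\end{lemm}
\begin{proof}
We start with a parity observation. If $b=1+o(1)$, $\kappa\ge J$, and the integers $n,n',n''$
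are bounded, then \eqref{dl} gives
\begin{equation}\label{parity}
\omega(\kappa+b,n'')-2\omega(\kappa,n')+\omega(\kappa-b,n)
=\frac{n''^2-2n'^2+n^2-1+o(1)}{4\kappa^{3/2}} .
\end{equation}
This does not vanish when $n\equiv n''\pmod2$.

Assume that the type of $k_1$ differs from those of $k_2$ and $k_3$. Put
$\Omega=\omega(k_2)+\omega(k_3)-\omega(k_1)$, so that $\omega(k)=\Omega$. We count the signals
among $k_1,k_2,k_3$, and we use the symmetry in $(k_2,k_3)$.

\emph{No signal.} Then $\Omega=1+o(1)$, so $|k|=1+o(1)$. If $k_1$ is a cross-wave, then
$|k|=\sqrt5+o(1)$, which is excluded. Let $k_1=(b,0)$ be a pulse. If $k_2$ and $k_3$ are
cross-waves, then $k=(-b,0)$ and $\sqrt b=2-\sqrt b$, which contradicts $b>1$. If
$k_2=(b+\delta,0)$, with $\delta\ne0$, and $k_3$ is a cross-wave, then
$\omega(k)=1+O(\delta^2)$, whereas $\Omega=1+(\frac12+o(1))\delta$. Three pulses are excluded
by the strict concavity of the square root.

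\emph{One signal.} It is not $k_1$, since $\Omega>0$. Say that it is $k_2$. If $k_1$ and $k_3$
are pulses that differ by $(\delta,0)$, then $\omega(k)-\omega(k_2)=o(\delta)$, whereas
$|\Omega-\omega(k_2)|=(\frac12+o(1))|\delta|$. So one of them is a cross-wave and the other is
$\mathbf P_j$. Then $k-k_2=(\sigma b_j,\pm1)$ and
$\Omega-\omega(k_2)=\sigma(\omega_{j+1}-\omega_j)$ for some sign $\sigma$. If $k_2$ has type
$\mathbf S_j$ and $\sigma=+$, or type $\mathbf S_{j+1}$ and $\sigma=-$, the quartet is an
exchange. The other two cases contradict \eqref{parity}.

\emph{Two signals.} If they are $k_2$ and $k_3$, then $\Omega\sim2\sqrt{\kappa_j}$ and
$\omega(k)\sim\sqrt{2\kappa_j}$, which is impossible. If they are $k_1$ and $k_2$, then
$k-k_3=(\sigma b_j,\pm1)$ and $\Omega-\omega(k_3)=\sigma(\sqrt{b_j}-1)$, so $|k|=1+o(1)$. If
$k_3$ is the pulse, this forces $\sigma=-$, and we have an exchange. If $k_3$ is a cross-wave,
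it forces $k=(\sigma b_j,0)$. Then $\sigma=+$ because $b_j\ne1$, and we again have an
exchange.

\emph{Three signals.} Then $k_2$ and $k_3$ have the same type, so the second components of $k$
and $k_1$ have the same parity. This contradicts \eqref{parity}.
\end{proof}

A \emph{packet} is a function $f(\tau,X)$ together with a type. It contributes $f$ to $a_k$ if
the type contains one wave vector $k$, and $f/\sqrt2$ to both amplitudes if it contains two.
Packets of equal type will have disjoint supports.

The passive quartets contribute to the equation of a packet $f_\nu$ the term
$$
-iW_\nu f_\nu,\qquad W_\nu=\sum_{\nu'}c_{\nu\nu'}|f_{\nu'}|^2 .
$$
The numbers $c_{\nu\nu'}$ are real. Indeed, by reflection invariance, $c_{\nu\nu'}$ is a
positive multiple of the sum of $T$ over all passive quartets formed with the two types, and
this set is stable under exchange of the two pairs. We have $|c_{\nu\nu'}|\le N^C$, and
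$|c_{\nu\nu'}|\le C$ when neither packet is a signal. Where only passive quartets occur, the
moduli are transported and the phases are obtained by integration along characteristics.

\subsection{One collision}
Fix $j$ and write $v=v_j$, $v'=v_{j+1}$, $c=c_j$. By Lemma~\ref{L:res} and \eqref{ladder}, for
packets $S,S',A,P$ of types $\mathbf S_j,\mathbf S_{j+1},\mathbf A,\mathbf P_j$, system
\eqref{res} is equivalent to
\begin{equation}\label{4w}
\left\{
\begin{aligned}
(\partial_\tau+v\partial_X+iW_S)S&=-i\bar g\,A\bar PS',\\
(\partial_\tau+v'\partial_X+iW_{S'})S'&=-ig\,\bar APS,\\
(\partial_\tau+iW_A)A&=-ig\,PS\ov{S'},\\
(\partial_\tau+c\,\partial_X+iW_P)P&=-i\bar g\,A\bar SS'.
\end{aligned}
\right.
\end{equation}
Here $g$ is twice the coefficient of Proposition~\ref{P:coef}, so $|g|\asymp j$.

Fix smooth functions $\chi,h,f\ge0$ as follows. The function $\chi$ is supported in $[-3,3]$
and equals $1$ on $[-2,2]$. The functions $h$ and $f$ are supported in $[-1,1]$, with
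$\int h=\int f^2=1$. Put
\begin{equation}\label{param}
\alpha=j^{-3/5},\qquad d=j^{2/5},\qquad
\beta(Y)=\frac{\pi(c-v)}{2|g|\alpha d}\,h\Bigl(\frac Yd\Bigr).
\end{equation}
Then $\|\beta\|_{L^\infty}\les j^{-4/5}$ and
\begin{equation}\label{cost}
\|\alpha\chi\|_{L^2}^2+\|\beta\|_{L^2}^2\les j^{-6/5}.
\end{equation}

We say that a smooth function $S(X)$ is \emph{$(e,\ell)$-good at $X_0$} if it is supported in
$|X-X_0|\le\ell$, if $\|S\|_{L^2}\le\mu$ and $\|S\|_{L^\infty}\le N^4\mu$, and if
$$
\|S-\mu e^{i\varphi}f(\cdot-X_0)\|_{L^2}\le e\mu
$$
for some real affine function $\varphi$.

\begin{lemm}\label{L:coll}
Let $J$ and $m_1$ be large, and let $3\le\ell\le4$. At time $\tau=-N^4$, let $S$ be
$(e,\ell)$-good at $v\tau$. There is a smooth real function $\vartheta$ with the following
property. The solution of \eqref{4w} which at that time has
$$
S'=0,\qquad A=\alpha\chi(X),\qquad P=(\beta e^{i\vartheta})(X-c\tau)
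$$
exists and is smooth for $|\tau|\le N^4$. Each packet stays within distance $N^2$ of the line
through the origin whose slope is its velocity. At time $\tau=N^4$, the function $S'$ is
$(e',\ell')$-good at $v'\tau$, where
$$
e'=e+Cj^{-11/10}+N^C\mu^2,\qquad\ell\le\ell'\le\ell+Cj^{-11/10}.
$$
The constant $C$ does not depend on $m_1$.
\end{lemm}
\begin{proof}
{\sc Step} 1. \emph{Bounds.} These hold for any $\vartheta$. From \eqref{4w},
$$
\partial_\tau(|S|^2+|S'|^2)+\partial_X(v|S|^2+v'|S'|^2)=0 .
$$
Thus $\|S\|_{L^2}^2+\|S'\|_{L^2}^2\le\mu^2$. Integrating on one side of a line of slope
$\lambda$, we also get
$$
\Bigl|\int\bigl((v-\lambda)|S|^2+(v'-\lambda)|S'|^2\bigr)\,d\tau\Bigr|\le\mu^2
$$
along that line. We use this with \eqref{speeds}. Along the characteristics of $A$ and $P$, it
gives $\int|SS'|\,d\tau\les N^{1/2}\mu^2$. The potentials $W$ are real, so
\begin{equation}\label{moduli}
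|A|=\alpha\chi(X)+O(N^{3/2}\mu^2),\qquad|P|=\beta(X-c\tau)+O(N^{3/2}\mu^2),
\end{equation}
and in particular $|A|,|P|\le1$. Along the characteristics of $S'$, it gives
$\int|S|^2d\tau\les N^{3/2}\mu^2$. By the Cauchy--Schwarz inequality,
$$
|S'|\les N\cdot N^2\cdot N^{3/4}\mu,
$$
so that $|S'|\le N^4\mu$. In the same way $|S|\le2N^4\mu$. The system is semilinear and its
solution stays bounded, so this solution exists and is smooth on the whole interval.

\smallskip\noindent{\sc Step} 2. \emph{Supports.}
Let $\tau_0=3(d+4)$ and $\ell'=\ell+2(v-v')\tau_0$. Note that $(v-v')\tau_0\les j^{-11/10}$.
Before time $-\tau_0$ the pulse has not reached $S$, and the right-hand sides of \eqref{4w}
vanish. The pair $(S,S')$ solves a linear homogeneous system with speeds $v$ and $v'$. For
$|\tau|\le\tau_0$ it is therefore supported where both $|X-v\tau|\le\ell'$ and
$|X-v'\tau|\le\ell'$, and so are all the right-hand sides.

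Consequently, at time $\tau_0$, the functions $S'$ and $A$ vanish for $X>v'\tau+\ell'$, while
$S$ and $P$ vanish for $X<v\tau-\ell'$. These two properties persist. Indeed $(S',\bar A)$
solves a linear homogeneous system with speeds at most $v'$, and $(S,\bar P)$ solves one with
speeds at least $v$. Each right-hand side contains a factor from each pair. For
$\tau\ge\tau_0$ it is thus supported in the triangle
$$
v\tau-\ell'\le X\le v'\tau+\ell' .
$$
In this triangle we have $|X-v\tau|\le\ell'$, $|X-v'\tau|\le\ell'$ and $\tau\les N^{3/2}$.
All the statements on supports follow.

\smallskip\noindent{\sc Step} 3. \emph{Reduction to a linear system.}
Put $Y=X-c\tau$. Let $(A^0,P^0)$ be the solution with the same data for $A$ and $P$, but with
$S=S'=0$. Then $|A^0|=\alpha\chi(X)$ and $|P^0|=\beta(Y)$. By Step~1, the potentials $W$
differ from the corresponding potentials $W^0$ by $O(N^C\mu^2)$. Integration along
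characteristics gives $|A-A^0|+|P-P^0|\le N^C\mu^2$. The first two equations of \eqref{4w}
conserve the $L^2$ norm of $(S,S')$ for any given $A$, $P$ and real $W$. We may therefore
replace $(A,P,W)$ in them by $(A^0,P^0,W^0)$, at the cost of an error $N^C\mu^3$ in $L^2$.

\smallskip\noindent{\sc Step} 4. \emph{The phases.}
The potential $W_S^0$ is a combination of $\chi(X)^2$ and $\beta(Y)^2$. Hence
$W_S^0=(\partial_\tau+v\partial_X)\theta$, where $\theta$ is a combination of the primitives
of these two functions. Define $\theta'$ similarly for $S'$. The function $\theta$ is constant
on $|X-v\tau|\le4$ at the initial time, and $\theta'$ is constant on $|X-v'\tau|\le5$ at the
final time. Write
$$
S=e^{-i\theta+i\varphi(X-v\tau)}s_0,\qquad S'=e^{-i\theta'+i\varphi'(X-v'\tau)}s_1,
$$
where $\varphi$ and $\varphi'$ are real affine functions. We choose $\varphi$ so that
$\|s_0-\mu f(X-v\tau)\|_{L^2}\le e\mu$ at the initial time. The linear system becomes
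\begin{equation}\label{rabi}
(\partial_\tau+v\partial_X)s_0=-i\ov{\Gamma_1}\,s_1,\qquad
(\partial_\tau+v'\partial_X)s_1=-i\Gamma_1s_0,
\end{equation}
where $\Gamma_1=g\ov{A^0}P^0e^{i(\theta'-\theta+\varphi-\varphi')}$.

In the strip $|X|\le2$, where $\chi=1$, each of $\theta$, $\theta'$ and the phase of $A^0$ is
the sum of a linear function of $(\tau,X)$ and a function of $Y$. The same holds for the phase
of $P^0$, up to the term $-c_{PP}\beta(Y)^2X/c$, which is $O(j^{-8/5})$. Every linear function
is a combination of $Y$ and $X-v'\tau$. We can therefore choose $\varphi'$ and $\vartheta$ so
that
$$
\Gamma_1=\bigl(1+O(j^{-8/5})\bigr)\Gamma(Y)\quad\text{for }|X|\le2,
\qquad\text{where }\Gamma=|g|\alpha\beta .
$$

\smallskip\noindent{\sc Step} 5. \emph{The conversion.}
Let $\Theta(Y)=(c-v)^{-1}\int_Y^\infty\Gamma$. Then
$(\partial_\tau+v\partial_X)\Theta=\Gamma$. By \eqref{param}, $\Theta$ equals $0$ ahead of the
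pulse and $\pi/2$ behind it. We compare $(s_0,s_1)$ with
$$
\bigl(\mu f(X-v\tau)\cos\Theta,\ -i\mu f(X-v'\tau)\sin\Theta\bigr).
$$
This pair solves \eqref{rabi} up to an error supported where it meets the pulse. There we have
$|\tau|\le\tau_0$ and $|X|\le1+v\tau_0\le2$, because $v\tau_0\les j^{-1/10}$. The error is
bounded pointwise by
$$
C\mu\,\Gamma\,\bigl(j^{-8/5}+(v-v')\tau_0\bigr)\les\mu\,d^{-1}j^{-11/10}.
$$
Its norm in $L^1_\tau L^2_X$ is thus $O(\mu j^{-11/10})$. Since \eqref{rabi} conserves the
$L^2$ norm, we obtain at the final time
$$
\|s_1+i\mu f(X-v'\tau)\|_{L^2}\le(e+Cj^{-11/10})\mu .
$$
With Steps 1 to 3, this proves the lemma.
\end{proof}

\subsection{Placing the collisions}
The $j$th collision takes place at a point $O_j=(\tau_j,X_j)$, $J\le j<N$, where
$$
O_J=(N^4,0),\qquad N^7\le\tau_j-\tau_{j-1}\le2N^7,\qquad
X_j-X_{j-1}=v_j(\tau_j-\tau_{j-1}).
$$
Let $\cV_j$ be the box $|\tau-\tau_j|\le N^4$, $|X-X_j|\le N^4$. A \emph{tube} is the set of
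points whose distance in $X$ from a given line is at most $N^2$. The tubes of the packets
$A_j,P_j,S_j,S_{j+1}$ are centered on the lines through $O_j$ with slopes $0,c_j,v_j,v_{j+1}$.
The tube of $S_{j+1}$ is restricted to $\tau\ge\tau_j-N^4$.

\begin{lemm}\label{L:geom}
The times $\tau_j$ can be chosen so that:
\begin{enumerate}[(a)]
\item the box $\cV_j$ meets only the tubes of $A_j,P_j,S_j,S_{j+1}$;
\item a point outside the boxes never lies in two signal tubes, nor in three tubes of three
different kinds;
\item tubes of packets of equal type are disjoint.
\end{enumerate}
\end{lemm}
\begin{proof}
For $l\ne j$, the lines of $A_l$ and $P_l$ pass at distance $\gtrsim N^{13/2}$ from $O_j$. For
$i<j$, the line of $S_i$ is ahead of that of $S_j$ by
$$
\sum_{l=i}^{j-1}(v_l-v_{l+1})(\tau-\tau_l).
$$
By \eqref{speeds}, this is $\gtrsim N^{11/2}$ if $\tau\ge\tau_j-N^4$. The same bound holds if
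$i\le j-2$ and $\tau\ge\tau_{j-1}-N^4$. If $i=j-1$ and $\tau\ge\tau_{j-1}+N^4$, the gap is
$\gtrsim N^{5/2}$. This proves (a), (c) and the first part of (b), for any choice of the
times.

For the second part of (b) we choose the $\tau_j$ in order. The choice of $\tau_j$ adds the
three tubes of $A_j,P_j,S_{j+1}$. Two tubes of different kinds have slopes differing by
$\gtrsim N^{-1/2}$, so they meet in a set of diameter $O(N^{5/2})$. In particular two new tubes
meet only inside $\cV_j$. It remains to make the new tubes avoid the $O(N^2)$ intersections of
old tubes of different kinds. As $\tau_j$ varies, a new line of slope $\lambda$ is translated
at the rate $|v_j-\lambda|\gtrsim N^{-3/2}$. Each intersection thus excludes a set of times of
length $O(N^4)$. The total excluded length is $O(N^6)$, which is less than $N^7$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:cascade}}
At $\tau=0$, let $S_J$ be the function $\mu f$ centered on its line, and let the other signals
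vanish. Let $|A_j|$ and $|P_j|$ be the functions $\alpha\chi$ and $\beta$ of \eqref{param},
centered on their lines. The initial phases of $A_j$ and $P_j$ are chosen by induction on $j$.

During the window $|\tau-\tau_j|\le N^4$, we let $S_j,S_{j+1},A_j,P_j$ evolve by \eqref{4w}. At
all other times, and for all other packets, we keep only the passive terms. As long as the
packets stay in their tubes, Lemmas~\ref{L:res} and~\ref{L:geom} show that this is exactly
system \eqref{res}, for every $k$. Indeed, outside the boxes, the types present at a point
belong to one of the sets of Lemma~\ref{L:res}. They never include three members of an
exchange, since this would require two signals or all three kinds.

Before the $j$th window, $A_j$ and $P_j$ act on the other packets only through their moduli.
Multiplying the initial value of one of them by a smooth unimodular function simply multiplies
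that packet by the transported function. We can therefore give $A_j$ and $P_j$, at time
$\tau_j-N^4$, the phases required by Lemma~\ref{L:coll}, without changing anything else before
that time. The lemma then keeps the four packets in their tubes.

Between two windows, the new signal $S_{j+1}$ travels from $O_j$ to $O_{j+1}$ and meets no
other packet. Indeed the older signals are ahead of it. The lines of $A_l$ and $P_l$ cross the
broken line $O_JO_{J+1}\cdots$ only at $O_l$, with a difference of slopes $\gtrsim N^{-1/2}$.
So $S_{j+1}$ only acquires the phase due to its own potential, which is $O(N^C\mu^2)$.

Initially $S_J$ is $(0,3)$-good. By induction, each new signal is $(e,\ell)$-good with
$$
e\le C\sum_{j\ge J}j^{-11/10}+N^{C+1}\mu^2,\qquad
3\le\ell\le3+C\sum_{j\ge J}j^{-11/10}.
$$
If $J_0$ and $m_1$ are large, then $e\le1/2$ and $\ell\le4$ throughout. At time
$\tau_*=\tau_{N-1}+N^4$ we get $\|S_N\|_{L^2}\ge\mu/2$, and $\kappa_N\ge N$. Finally, by
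\eqref{cost}, the squared $L^2$ norms of the cross-waves and pulses add up initially to
$O(J^{-1/5})$. \qed

\section{Instability and generic growth}\label{S:end}

We now fix $s_0\ge m_1+1$, large enough for Proposition~\ref{P:approx}.

\begin{proof}[Proof of Theorem~\ref{T2}]
Take the configuration of Proposition~\ref{P:cascade}, and set
$$
u_*=\sqrt2\,\Lambda^{1/2}a^\eps(0)\in H^\infty_{\rm ev},\qquad t_*=\tau_*\eps^{-2}.
$$
As $\eps\to0$, the terms of $a^\eps$ concentrate at distinct frequencies. Hence
$$
\limsup_{\eps\to0}\|u_*\|_{H^s}^2\le C_s\bigl(J^{-1/5}+J^{2s+1/2}N^{-2m_1}\bigr).
$$
We choose $J$, and then $N$, so large that the right-hand side is less than $\delta^2$.

Suppose that $u$ is a solution on $[0,t_*]$ with datum $u_*$ and with
$\|u(t)\|_{H^{s_0}}\le R$. If $\eps$ is small, Propositions~\ref{P:approx}
and~\ref{P:cascade} give $\|\mathbf 1_{|D|\ge N/2}\,z(t_*)\|_{L^2}\ge\mu/2$. Therefore
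$$
R\ge\|u(t_*)\|_{H^{s_0}}\ge(N/2)^{s_0}\,\frac\mu2\ge2^{-s_0-1}N .
$$
This is false if we also took $N>2^{s_0+1}R$. We fix such an $N$, and then $\eps$. With these
choices $\|u_*\|_{H^s}\le\delta$, and the datum $u_*$ has no solution bounded by $R$ on
$[0,t_*]$.

Now let $u_0\in H^{s_0}$. Suppose that the data $u_0+u_*(x_1-\lambda_n,x_2)$ have solutions
bounded by $R$ on $[0,t_*]$, for some sequence $\lambda_n\to+\infty$. By translation
invariance, so do the data $u_0(x_1+\lambda_n,x_2)+u_*$. These converge weakly to $u_*$, and
Lemma~\ref{L:weak} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
For an integer $R\ge1$, let $E_R$ be the set of $u_0\in H^s_{\rm ev}$ having a solution on
$[0,\infty)$ bounded by $R$ in $H^{s_0}$. By Lemma~\ref{L:weak}, $E_R$ is closed. Every
neighborhood of $0$ in $H^s_{\rm ev}$, also when $s=\infty$, contains all the functions of
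$H^\infty_{\rm ev}$ that are small enough in one Sobolev norm. These norms are translation
invariant, so Theorem~\ref{T2} shows that $E_R$ has empty interior. The set in the statement is
$\bigcup_RE_R$. Its complement is a dense $G_\delta$ by Baire's theorem. Evenness of $u_0$
played no role, so the same argument applies in $H^s$.
\end{proof}

\end{document}
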